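\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inte}{int}

\title[Minimal geodesics and minimal fillings]{Manifolds with minimal geodesics need not be minimal fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Ivanov's conjecture that every Riemannian metric with minimal geodesics is a minimal
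filling. In dimension at least three it fails, by an arbitrarily large factor, on every compact
connected manifold with boundary: in particular on the ball, where the curvature can be taken
constant and positive, or pinched and negative. Moreover, we answer a converse question of Ivanov
by exhibiting minimal fillings whose geodesics are not all minimal.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
In \cite{Gr1} Gromov began the study of the lower bounds that the distances between boundary
points impose on the volume of a Riemannian manifold. A compact manifold $M$ is a
\emph{minimal filling} if $\vol(M')\geq\vol(M)$ whenever $M'$ is compact (and orientable, if $M$
is), has the same boundary, and its distances between boundary points are at least those of $M$.
The notion is closely tied to Michel's boundary rigidity problem \cite{Mi}: the equality case
of the volume inequality is one of the main ways to recover a metric from its boundary distances.

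Known minimal fillings include the regions of Euclidean space \cite{Be,Gr1} and of negatively
curved symmetric spaces \cite{BCG}, their small perturbations \cite{BI1,BI2,Ru}, and thin tubular
neighborhoods of submanifolds of simple manifolds \cite{TB}. Local versions of the inequality are
proved in \cite{CDS,Iv4}. In all these cases every geodesic is a shortest path. Burago and Ivanov
conjectured that this property, together with the strict convexity of the boundary and the absence
of conjugate points, forces filling minimality (see \cite{BI1,Iv3}). Manifolds satisfying the three
conditions are called \emph{simple}.

Convexity has been regarded as the least important of the three. It is described as a convenience
assumption in \cite[Section 1.3]{Iv3}, and in the introduction of \cite{Iv2} Ivanov formulates the
conjecture without it:
\begin{quote}
\emph{every smooth Riemannian metric with minimal geodesics is a minimal filling.}
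\end{quote}
In the same paper, improving on \cite{Iv1}, he proves this for the $2$-disc, among competitors
which are again discs. The analogous conjecture for boundary rigidity concerns the
\emph{strongly geodesically minimizing} (SGM) manifolds of Croke \cite{Cr}, whose boundary is also
allowed to be non-convex.

In this paper we show that Ivanov's conjecture is false in every dimension $n\geq2$. For $n\geq 3$
it cannot be repaired by fixing the topology, by asking for negative curvature, or by inserting a
constant in the inequality. Our examples have non-convex boundary, and we do not decide the
conjecture for simple manifolds. They show that any proof of it must use convexity.

\subsection{Minimal geodesics do not imply filling minimality}
Manifolds, metrics and domains are smooth, and domains are compact and connected. We write $d_M$,
or $d_g$, for the length distance of $(M,g)$, computed along paths in $M$. A geodesic is a unit
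speed solution of the geodesic equation. Following \cite{Iv2}, where the definition is written for
discs, $g$ has \emph{minimal geodesics} if each geodesic in the interior of $M$ is a shortest path.
Our examples satisfy a more restrictive condition.

\begin{definition}\label{d:smg}
A compact Riemannian manifold $(M,g)$ has \emph{strongly minimal geodesics} if every geodesic
segment contained in $M$, even one touching $\de M$, is the unique shortest path between its
endpoints and has no conjugate points.
\end{definition}

Such a manifold is SGM and non-trapping, and any two of its points are joined by at most one
geodesic. We will only need competitors defined on $M$ itself. Thus we call a metric $h$ on $M$
\emph{admissible} if $d_h\geq d_g$ on $\de M\times\de M$, and we set
\begin{equation}\label{e:Lambda}
\Lambda(M)=\Lambda(M,g):=\inf\big\{\vol(M,h)\,:\,h\text{ is admissible}\big\}.
\end{equation}
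If $\Lambda(M)<\vol(M)$, then $M$ is not a minimal filling. Our first result is the following.

\begin{theorem}\label{t:closed}
Let $X$ be a closed connected Riemannian manifold of dimension $n\geq2$ and let $\eps>0$. Then there
is a domain $M\subset X$ with strongly minimal geodesics such that
\[
\vol(X\setminus M)<\eps\qquad\text{and}\qquad\Lambda(M)<\eps.
\]
If $n\geq3$, then $M$ is diffeomorphic to the complement of an open ball in $X$. If $n=2$, it is the
complement of finitely many disjoint discs.
\end{theorem}

Taking for $X$ the round sphere, we find that the main theorem of \cite{Iv2} has no analogue in
higher dimension.

\begin{corol}\label{c:ball}
For every $n\geq3$ and $\eps>0$ there are metrics $g$ and $h$ on the closed $n$-ball $B$ such that
$g$ has constant curvature $1$ and strongly minimal geodesics, and
\[
d_h\geq d_g\quad\text{on }\de B\times\de B,\qquad \vol(B,h)<\eps\,\vol(B,g).
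\]
\end{corol}

Flat and hyperbolic counterexamples follow in the same way, but they are not simply connected. The
next theorem removes all restrictions on the topology and keeps the curvature negative.

\begin{theorem}\label{t:pinched}
Let $M$ be any compact connected manifold of dimension $n\geq3$ with nonempty boundary and let
$\eps\in(0,1)$. Then $M$ carries a metric $g$ with strongly minimal geodesics and sectional
curvatures in $(-1-\eps,-1+\eps)$ such that $\Lambda(M,g)<\eps\,\vol(M,g)$.
\end{theorem}

\begin{remark}\label{r:flat}
On the ball there is no flat counterexample. Indeed, a simply connected flat manifold immerses
isometrically in $\R^n$, and Besicovitch's argument \cite{Be,Gr1} applies to the coordinates of the
immersion.
\end{remark}

The mechanism is that geodesics are much easier to stop than paths. We remove many small plates,
arranged in overlapping layers, so that every long geodesic hits one of them. The geodesics which
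survive are shorter than the injectivity radius, hence minimal. A path, on the other hand, can pass
between the plates at a negligible cost. So distances hardly change, and the new part of the
boundary can be filled with very little volume. Configurations of obstacles met by all long
geodesics are familiar from Sinai's dispersing billiards \cite{Si}, where they are said to have
finite horizon. Theorem \ref{t:pinched} also uses Gromov's $h$-principle for open manifolds.

\subsection{Filling minimality does not imply minimal geodesics}
Ivanov observes in \cite[Section 1.4]{Iv2} that minimality of geodesics is necessary for filling
minimality among Finsler metrics. He asks whether there are Riemannian minimal fillings with
non-minimal geodesics, and suggests the flat cylinder as a test case. We answer positively in all
dimensions.

\begin{theorem}\label{t:cylinder}
Let $n\geq2$, let $D\subset[0,1]\times\R^{n-2}$ be a domain and let $L\geq100$. Then the flat product
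$M=(\R/L\Z)\times D$ is a minimal filling, even among non-orientable competitors.
\end{theorem}

The interior of $M$ is foliated by closed geodesics. Therefore minimality of geodesics is neither
sufficient nor necessary for filling minimality. The proof is a localized version of
Besicovitch's argument. For the related question of the lens rigidity of flat cylinders,
see \cite{CH}.

The paper has three further sections. Section \ref{s:prel} collects the upper bounds for $\Lambda$.
In Section \ref{s:counter} we construct the obstacles and prove Theorems \ref{t:closed} and
\ref{t:pinched}, and in Section \ref{s:cyl} we prove Theorem \ref{t:cylinder}. The appendix contains
two elementary general position lemmas.

\section{Upper bounds for the filling volume}\label{s:prel}
In this section and the next, unless stated otherwise, $M$ and $N$ are compact connected Riemannian
$n$-manifolds with nonempty boundary, and subdomains carry the restricted metric. We denote
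$(n-1)$-dimensional volume by $\area$. A \emph{collar} of $\de N$ is the image of an embedding of
$\de N\times[0,1]$ in $N$ which is the identity on $\de N\times\{0\}$. The closure of the complement
of a collar is diffeomorphic to $N$.

\subsection{Piecewise smooth metrics}
To check that a metric is admissible, it suffices to find for each $p\in\de M$ a function which is
$1$-Lipschitz for that metric and equals $d_g(p,\cdot)$ on $\de M$. We will build such functions with
McShane's formula: a $1$-Lipschitz function $f$ on a subset $A$ of a metric space has the
$1$-Lipschitz extension
\begin{equation}\label{e:mcshane}
x\mapsto\inf_{a\in A}\big(f(a)+d(a,x)\big).
\end{equation}

Suppose that a compact manifold $W$ is cut, by a closed two-sided hypersurface $S\subset\inte W$,
into compact pieces $W_i$ with metrics $h_i$ which need not match along $S$. We call $u:W\to\R$
\emph{short} if it is continuous and if on each $W_i$ it is Lipschitz with $|du|_{h_i}\leq1$ a.e.

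\begin{lemma}\label{l:smooth}
For every $\eta>0$ there is a smooth metric $h$ on $W$ with
$\vol(W,h)\leq\sum_i\vol(W_i,h_i)+\eta$, for which all short functions are $1$-Lipschitz.
\end{lemma}
\begin{proof}
Fix a smooth metric $G$ on $W$ with $G\geq h_i$ on each $W_i$. Let $\chi:W\to[0,1]$ be smooth, equal
to $1$ near $S$, and supported in a set of $G$-volume less than $\eta$. Put
$h:=\chi G+(1-\chi)h_i$ on $W_i$. This metric is smooth and satisfies the volume bound. A short
function $u$ is Lipschitz on $W$, and $|du|_h\leq1$ a.e.\ because $h\geq h_i$.
\end{proof}

\subsection{Additive errors}
An additive error in the boundary distances can be corrected by attaching a thin cylinder to the
boundary. This is a standard device (cp.~with \cite[Section 2.3]{Iv3}), which we need in the
following quantitative form.

\begin{lemma}\label{l:collar}
Let $g$ and $h$ be metrics on $M$ and let $\tau>0$. Assume that for each $p\in\de M$ there is a
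function $f_p:M\to\R$ such that:
\begin{itemize}
\item[(i)] $f_p$ is $1$-Lipschitz for $d_h$;
\item[(ii)] on each component of $\de M$, $f_p$ is $1$-Lipschitz for $d_g$;
\item[(iii)] $f_p\leq d_g(p,\cdot)\leq f_p+\tau$ on $\de M$.
\end{itemize}
Then
\[
\Lambda(M,g)\leq\vol(M,h)+2^{n/2}\,\tau\,\area(\de M,g).
\]
\end{lemma}
\begin{proof}
Give $\de M\times[0,\tau]$ the metric $2(g|_{\de M}+dt^2)$ and glue it to $(M,h)$ along $t=\tau$. The
resulting manifold $W$ is diffeomorphic to $M$ by a map sending $(x,0)$ to $x$. For $p\in\de M$ set
$u:=f_p+\tau$ on $M$ and
\[
u(x,t):=\min\big\{d_g(p,x)+t,\ f_p(x)+2\tau-t\big\}\quad\text{on }\de M\times[0,\tau].
\]
By (iii) we have $u(x,\tau)=f_p(x)+\tau$ and $u(x,0)=d_g(p,x)$. By (ii), on the cylinder $u$ has slope
at most $1$ both along $\de M$ and in $t$, so that $|du|^2\leq\frac12+\frac12$ there. Together with
(i), this shows that $u$ is short. Hence the metric given by Lemma \ref{l:smooth} is admissible, and
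we conclude by letting $\eta\downarrow0$.
\end{proof}

\subsection{Comparison with subdomains}
The next lemma compares $\Lambda$ on a manifold and on a subdomain, in both directions. In the second
part the competitor for $M$ is folded: it first crosses the removed collar outwards, and then
fills $\de N$.

\begin{lemma}\label{l:sub}
Let $(N,g)$ be given.
\begin{itemize}
\item[(i)] If $V\subset\inte N$ is a domain, then $\Lambda(N)\leq\Lambda(V)+\vol(N\setminus V)$.
\item[(ii)] Let $M\subset\inte N$ be a domain such that $C:=N\setminus\inte M$ is a collar of $\de N$.
If $d_M\leq d_N+\tau$ on $\de M\times\de M$, then
\[
\Lambda(M)\leq\Lambda(N)+\vol(C)+2^{n/2}\,\tau\,\area(\de M).
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $h$ be admissible for $V$, and consider the piecewise smooth metric equal to $h$ on $V$ and
to $g$ on $N\setminus\inte V$. Fix $p\in\de N$ and set $u:=d_N(p,\cdot)$ on $N\setminus\inte V$. On
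$\de V\times\de V$ we have $d_N\leq d_V\leq d_h$. Thus \eqref{e:mcshane} extends $u$ to a short
function on $N$, and Lemma \ref{l:smooth} gives the conclusion.

(ii) Let $h$ be admissible for $N$. Take a second copy $C'$ of $(C,g)$ and glue it to $(N,h)$ along
$\de N$. The result is $W=M\cup C\cup C'$, and $\de W$ is the copy of $\de M$ lying in $C'$. Since $C$
is a collar, $C\cup C'$ is diffeomorphic to $\de M\times[0,2]$ by a map which is the natural
identification with $\de M$ at both ends. So $W$ is diffeomorphic to $M$ by a map which is the
identity on the boundary.

For $p\in\de M$, let $f_p$ be the copy on $C'$ of the function $d_N(p,\cdot)$, computed with $g$. Its
restriction to $\de N$ is $1$-Lipschitz for $d_h$, so \eqref{e:mcshane} extends $f_p$ to a short
function on $W$. On $\de W=\de M$ we have $f_p=d_N(p,\cdot)$, and there
$d_N\leq d_M\leq d_N+\tau$. Hence Lemma \ref{l:collar} applies to the smooth metric provided by
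Lemma \ref{l:smooth}, whose volume is at most $\vol(N,h)+\vol(C)+\eta$.
\end{proof}

We also record that, if there is a $\lambda$-Lipschitz diffeomorphism $\Phi:N\to N_0$, then
\begin{equation}\label{e:bilip}
\Lambda(N_0)\leq\lambda^n\Lambda(N).
\end{equation}
Indeed, $\lambda^2\Phi_*h$ is admissible for $N_0$ whenever $h$ is admissible for $N$.

\section{Construction of the counterexamples}\label{s:counter}
Theorem \ref{t:closed} for $n\geq3$ and Theorem \ref{t:pinched} both rest on the following
approximation result. It says that strong minimality of geodesics can be imposed on any manifold,
at an arbitrarily small cost in volume and in $\Lambda$.

\begin{propos}\label{p:approx}
Let $n\geq3$. For every $N$ and every $\eps>0$ there is a domain $M\subset N$, diffeomorphic to $N$
and with strongly minimal geodesics, such that
\[
\vol(N\setminus M)<\eps\qquad\text{and}\qquad\Lambda(M)<\Lambda(N)+\eps.
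\]
\end{propos}

\subsection{Obstacles}
Let $\ell>0$. A closed, possibly disconnected, two-sided hypersurface $\Sigma\subset\inte N$ is an
\emph{$\ell$-wall} if every geodesic $\gamma:[0,\ell]\to N$ meets $\Sigma$ transversally at some time
in $(0,\ell)$. Walls exist after a small perturbation of $\de N$, see Lemma \ref{l:wall}. We now
replace a wall by a family of small balls which stops geodesics but not paths.

\begin{lemma}\label{l:obstacles}
Let $N$ be compact and connected, of dimension $n\geq2$, with or without boundary. If $N$ has an
$\ell$-wall, then there is a constant $A$ with the following property. For every $\tau>0$ there are
disjoint smoothly embedded closed $n$-balls $B_1,\ldots,B_m\subset\inte N$ such that, for
$N':=N\setminus\bigcup_j\inte B_j$,
\begin{itemize}
\item[(a)] $\sum_j\vol(B_j)<\tau$, $\ \sum_j\area(\de B_j)\leq A$ and $\area(\de B_j)<\tau$ for each $j$;
\item[(b)] $N'$ contains no geodesic of length $\ell$;
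\item[(c)] $d_{N'}\leq d_N+\tau$ on $N'\times N'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Sigma$ be the wall. If it is empty, no balls are needed. Otherwise, use the normal exponential
map to identify a neighborhood $U\subset\inte N$ of $\Sigma$ with $\Sigma\times[-a,a]$. There the
metric reads $g_t+dt^2$, and we take $a$ so small that $\frac14g_0\leq g_t\leq4g_0$. In what follows
$C$ and $K$ denote constants depending only on $N$, $\Sigma$ and $a$.

For small $\rho>0$, let $\{y_1,\ldots,y_m\}$ be a maximal $\rho/2$-separated subset of $\Sigma$. Then
$m\leq C\rho^{1-n}$, and the open balls $D_j\subset\Sigma$ with center $y_j$ and radius $\rho$ cover
$\Sigma$. Each $y_j$ has fewer than $K$ other centers within distance $4\rho$. So we can choose, one
at a time, labels $k_j\in\{1,\ldots,K\}$ such that distinct centers with the same label are more than
$4\rho$ apart. For $0<s\leq\rho$ define the plates
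\begin{equation}\label{e:plates}
B_j:=\left\{(y,t)\in U\,:\,\frac{d_\Sigma(y,y_j)^2}{\rho^2}+\frac{(t-3k_js)^2}{s^2}\leq1\right\}.
\end{equation}
In normal coordinates of $\Sigma$ at $y_j$, the set $B_j$ is an ellipsoid. Plates with different labels
lie at different heights, and plates with the same label lie over disjoint sets, so the $B_j$ are
disjoint. They are contained in the interior of the slab $T:=\Sigma\times[0,(3K+2)s]$, and we assume
$(3K+2)\rho\leq a/2$. Finally,
\[
\area(\de B_j)\leq C\rho^{n-1}\qquad\text{and}\qquad\vol(B_j)\leq C\rho^{n}.
\]
Hence (a) holds for small $\rho$, with $A$ independent of $\rho$ and $s$.

\begin{claim}\label{cl:1}
For each fixed $\rho$, property {\rm(b)} holds if $s$ is small enough.
\end{claim}

Otherwise there are $s_i\downarrow0$ and geodesics $\gamma_i:[0,\ell]\to N$ avoiding the interiors of
the corresponding plates. A subsequence converges in $C^1$ to a geodesic $\gamma:[0,\ell]\to N$. At an
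interior time, $\gamma$ crosses $\Sigma$ transversally at a point $y$, and $y\in D_j$ for some $j$. By
transversality, for large $i$ the curve $\gamma_i$ passes through a point $(y',3k_js_i)$ with
$y'\in D_j$. This point lies in the interior of the $j$-th plate, which is a contradiction.

From now on $s=s(\rho)$ is chosen as in Claim \ref{cl:1}.

\begin{claim}\label{cl:2}
If $x,x'\in N'$ and $d_N(x,x')<a/2$, then $d_{N'}(x,x')\leq8\,d_N(x,x')+C\rho$.
\end{claim}

We first check that every point of $N'\cap T$ is joined to $\Sigma\times\{0\}$ by a path in $N'$ of
length at most $C\rho$. The levels $\Sigma_k:=\Sigma\times\{(3k+\frac32)s\}$, for $k=0,\ldots,K$, meet
no plate. Between $\Sigma_{k-1}$ and $\Sigma_k$ there are only the plates with label $k$, and there are
none below $\Sigma_0$ or above $\Sigma_K$. By \eqref{e:plates}, a point of $N'$ between $\Sigma_{k-1}$
and $\Sigma_k$ stays in $N'$ if it moves vertically away from the height $3ks$. So it is enough to
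descend from $\Sigma_k$ to $\Sigma_{k-1}$. If the starting point lies over no $\overline D_j$ with
$k_j=k$, we go straight down. If it lies over such a disc, we first move inside $\Sigma_k$ to a point
whose projection is at distance $2\rho$ from $y_j$. This point lies over no closed disc with label
$k$, and from there we go straight down. Each of the at most $K$ steps costs at most $4\rho+3s$.

Now let $\beta$ be a shortest path in $N$ from $x$ to $x'$, of length $b<a/2$. If $\beta$ misses $T$,
it lies in $N'$ and we are done. Otherwise it lies in $U$, and both $x$ and $x'$ are within vertical
distance $b$ of $T$. Thus they are joined to points $z,z'\in\Sigma\times\{0\}$ by paths in $N'\cap U$
of length at most $b+C\rho$. These two paths and $\beta$ form a path in $U$ from $z$ to $z'$. Its
projection to $\Sigma\times\{0\}\subset N'$ has length at most $2(3b+2C\rho)$. Adding up, we get
$d_{N'}(x,x')\leq8b+6C\rho$, which proves Claim \ref{cl:2}.

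All plates are within distance $C\rho$ of $\Sigma$. Therefore Claim \ref{cl:2} and Lemma
\ref{l:detour}, applied with $Z=\Sigma$ and $r=\rho$, give (c) for small $\rho$.
\end{proof}

\subsection{Restoring the topology}
For $n\geq3$ the obstacles can be connected to the boundary by tubes which affect neither the
distances nor the boundary area.

\begin{lemma}\label{l:tubes}
Let $n\geq3$, let $B_1,\ldots,B_m\subset\inte N$ be disjoint smoothly embedded closed $n$-balls, and
set $N':=N\setminus\bigcup_j\inte B_j$. For every $\tau>0$ there is a domain $M\subset N'\cap\inte N$
such that $N\setminus\inte M$ is a collar of $\de N$ and
\[
\vol(N'\setminus M)<\tau,\qquad\area(\de M)<\area(\de N')+\tau,\qquad d_M\leq d_{N'}+\tau\ \text{ on }M\times M.
\]
If $V\subset\inte N'$ is a domain with $N'\setminus V$ connected, we can also arrange that
$V\subset\inte M$.
\end{lemma}
\begin{proof}
Remove from $N'$ the points at distance less than $c$ from $\de N$, and call $Y$ the rest. Pushing
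inwards along the normals to $\de N$ gives diffeomorphisms $N'\to Y$ which tend to the identity in
$C^1$ as $c\downarrow0$. So for small $c$ the three estimates hold for $Y$, with $\tau/2$ in place of
$\tau$, and $V\subset\inte Y$.

Choose embedded arcs $\alpha_j\subset Y\setminus V$, where $\alpha_j$ joins $\de B_j$ to the level at
distance $c$ from $\de N$ and meets $\de Y$ only at its endpoints, transversally. Since $n\geq3$, we
may take the arcs disjoint. They have disjoint tubular neighborhoods in $Y\setminus V$, with
coordinates $(t,z)\in[0,1]\times\{|z|\leq1\}$, $z\in\R^{n-1}$, in which $\de Y=\{t=0\}\cup\{t=1\}$.
For small $r$, let $Y_r$ be obtained from $Y$ by removing the tubes $\{|z|<r\}$ and rounding the
corners with a fixed convex profile in the $(t,|z|)$-plane, scaled by $r$. Thus, in each chart,
\[
Y_r=\{|z|\geq\beta_r(t)\},\qquad\text{with } r\leq\beta_r\leq2r.
\]
The volume removed is $O(r^{n-1})$ and the boundary area added is $O(r^{n-2})$. Both tend to zero.

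Next, let $x,x'\in Y_r$ satisfy $d_Y(x,x')<a$, where $a$ is small and independent of $r$. Either a
shortest path between them misses all the sets $\{|z|\leq2r\}$, and then it lies in $Y_r$, or it is
contained in one of the charts. In the second case write $x=(t,z)$ and $x'=(t',z')$, and move both
points radially outwards to the radius $R:=\max\{|z|,|z'|,2r\}$. Then join them inside the cylinder of
radius $R$, by a great circle arc of the $(n-2)$-sphere followed by a segment in the $t$ direction.
This path lies in $Y_r$ and has length at most $C(|t-t'|+|z-z'|+r)$. In both cases
\[
d_{Y_r}(x,x')\leq C\big(d_Y(x,x')+r\big).
\]
By Lemma \ref{l:detour}, with $Z=\bigcup_j\alpha_j$, we get $d_{Y_r}\leq d_Y+\tau/2$ for small $r$.

We take $M:=Y_r$. The manifold $N\setminus\inte M$ is obtained from a collar of $\de N$ by $m$ boundary
connected sums with balls, performed on the side opposite to $\de N$. Such sums do not change the
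diffeomorphism type relative to $\de N$ (see \cite[Chapter VI]{Ko}). Hence $N\setminus\inte M$ is
again a collar.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:approx}]
Extend $N$ to a closed Riemannian manifold $X$ of the same dimension, and fix $\ell>0$ smaller than the
injectivity radius of $X$. A geodesic of length less than $\ell$ is the unique shortest path in $X$
between its endpoints, and it has no conjugate points. Therefore
\begin{equation}\label{e:horizon}
\text{a domain in $X$ with no geodesic of length $\ell$ has strongly minimal geodesics.}
\end{equation}
By Lemma \ref{l:wall} and \eqref{e:bilip}, there is a domain $N_0\subset N$, diffeomorphic to $N$, which
has an $\ell$-wall and satisfies
\[
\vol(N\setminus N_0)<\eps/2\qquad\text{and}\qquad\Lambda(N_0)<\Lambda(N)+\eps/2.
\]
Let $A$ be the constant given by Lemma \ref{l:obstacles} for $N_0$. For $\tau>0$, apply Lemma
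\ref{l:obstacles} and then Lemma \ref{l:tubes} to $N_0$. We obtain a domain $M$ which contains no
geodesic of length $\ell$, such that $N_0\setminus\inte M$ is a collar of $\de N_0$ and
\[
\vol(N_0\setminus M)<2\tau,\qquad\area(\de M)<\area(\de N_0)+A+\tau,\qquad d_M\leq d_{N_0}+2\tau.
\]
Lemma \ref{l:sub}(ii) now gives
\[
\Lambda(M)\leq\Lambda(N_0)+2\tau+2^{n/2+1}\,\tau\,\big(\area(\de N_0)+A+\tau\big).
\]
Since $N_0$ and $A$ do not depend on $\tau$, it remains to take $\tau$ small and use \eqref{e:horizon}.
\end{proof}

\subsection{Domains in a closed manifold}
\begin{proof}[Proof of Theorem \ref{t:closed}]
Let $g$ be the metric of $X$, and assume first that $n\geq3$. Let $N$ be the complement of an open
geodesic ball of small radius $r$. Then $d_N\leq Cr$ on $\de N\times\de N$ and
$\area(\de N)\leq Cr^{n-1}$. Apply Lemma \ref{l:collar} with $f_p=0$ and $h=\lambda^2g$, and let
$\lambda\downarrow0$. We find $\Lambda(N)\leq Cr^n$. Also $\vol(X\setminus N)\leq Cr^n$. For small $r$,
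the conclusion follows from Proposition \ref{p:approx}.

Now let $n=2$, and fix $\ell$ smaller than the injectivity radius of $X$. By Lemma \ref{l:wall}, $X$ has
an $\ell$-wall. Let $M:=X\setminus\bigcup_j\inte B_j$ be given by Lemma \ref{l:obstacles}. It is
connected by (c), it has strongly minimal geodesics by (b) and \eqref{e:horizon}, and
$\vol(X\setminus M)<\tau$.

Let $\Delta$ be the diameter of $M$, and let $\psi$ be a smooth function on $M$ equal to $j\Delta$ on
$\de B_j$. For the metric $h:=\lambda^2g+d\psi^2$, distinct boundary circles are at distance at least
$\Delta$, and $\vol(M,h)\to0$ as $\lambda\downarrow0$. For $p\in\de M$ define
\[
f_p:=\min_{x\in\de B_j}d_M(p,x)\quad\text{on }\de B_j.
\]
This function is constant on each circle and takes values in $[0,\Delta]$. So it is $1$-Lipschitz for
$d_h$, and we extend it to $M$ by \eqref{e:mcshane}. Each circle has length less than $\tau$, hence
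$f_p\leq d_M(p,\cdot)\leq f_p+\tau$ on $\de M$. Lemma \ref{l:collar} yields $\Lambda(M)\leq2\tau A$, and
we conclude by taking $\tau$ small.
\end{proof}

Corollary \ref{c:ball} is the case in which $X$ is the unit sphere.

\subsection{Negative curvature}
We use the relative $h$-principle of Gromov in the following form (see \cite[Section 2.2.2]{Gr2} and
\cite[Section 7.2]{EM}). Let $W$ be a noncompact connected manifold without boundary, and let
$V\subset W$ be a domain with $W\setminus V$ connected. Let $\mathcal R$ be an open,
$\mathrm{Diff}(W)$-invariant subset of the bundle of $2$-jets of Riemannian metrics on $W$. Suppose that
$\mathcal R$ has a continuous section which, near $V$, is the $2$-jet of a metric $g_*$. Then there is a
metric on $W$ which equals $g_*$ near $V$ and whose $2$-jet lies in $\mathcal R$ everywhere.

\begin{proof}[Proof of Theorem \ref{t:pinched}]
\emph{Step 1: a hyperbolic solid torus.} Fix a closed Euclidean ball
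$D\subset\{y\in\R^{n-1}:y_{n-1}\geq1\}$. For $\eta>0$ consider $V:=(\R/\eta\Z)\times D$ with the
hyperbolic metric
\[
g_*:=\frac{d\theta^2+|dy|^2}{y_{n-1}^2}.
\]
Then $\vol(V)=c_1\eta$ and $\area(\de V)=c_2\eta$, where $c_1,c_2>0$ depend only on $D$. Let $d_D$ be
the length distance of $|dy|^2/y_{n-1}^2$ on $D$, and let $\pi:V\to D$ be the projection. The fibers
of $\pi$ have length at most $\eta$, so
\[
d_D(\pi(p),\pi(x))\leq d_V(p,x)\leq d_D(\pi(p),\pi(x))+\eta.
\]
Thus Lemma \ref{l:collar} applies with $\tau=\eta$, $f_p=d_D(\pi(p),\pi(\cdot))$ and
$h=(\lambda^2d\theta^2+|dy|^2)/y_{n-1}^2$. Letting $\lambda\downarrow0$, we obtain
\begin{equation}\label{e:V}
\Lambda(V)\leq2^{n/2}c_2\,\eta^2.
\end{equation}

\emph{Step 2: extension of the metric.} Embed a slightly larger solid torus in a coordinate ball of
$W:=\inte M$, as a tubular neighborhood of a circle. Since $n\geq3$, the set $W\setminus V$ is connected.
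Extend $g_*$ from a neighborhood of $V$ to an arbitrary metric on $W$, still called $g_*$. Let
$\mathcal R$ be the set of $2$-jets with all sectional curvatures in $(-1-\eps,-1+\eps)$.

Let $T$ be the curvature tensor of $g_*$ minus the tensor of constant curvature $-1$, with the sign
convention that $R_{ijij}$ is a sectional curvature. At $x\in W$, in normal coordinates $\xi$ centered
at $x$, consider the $2$-jet of
\[
(g_*)_{ij}+\tfrac13\,T_{ikjl}(x)\,\xi^k\xi^l.
\]
It has constant curvature $-1$ at $x$ and does not depend on the choice of the normal coordinates.
These jets form a continuous section of $\mathcal R$, which is the $2$-jet of $g_*$ near $V$ because
$T$ vanishes there. By the $h$-principle, $W$ has a metric $g$ which equals $g_*$ near $V$ and has
sectional curvatures in $(-1-\eps,-1+\eps)$.

\emph{Step 3: removing the excess volume.} Let $N_1\subset W$ be the closure of the complement of a
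thin collar of $\de M$, so that $V\subset\inte N_1$ and $N_1\setminus V$ is connected. By Vitali's
covering theorem there are finitely many disjoint smooth closed balls in $\inte N_1\setminus V$ which
cover $N_1\setminus V$ up to a set of volume less than $\eta^2$. Their removal does not disconnect
$N_1\setminus V$. Lemma \ref{l:tubes} then gives a domain $N$, diffeomorphic to $M$, with
$V\subset\inte N$ and $\vol(N\setminus V)<\eta^2$. By Lemma \ref{l:sub}(i) and \eqref{e:V},
\[
\Lambda(N)\leq\big(2^{n/2}c_2+1\big)\eta^2\qquad\text{and}\qquad\vol(N)\geq c_1\eta.
\]

Finally, apply Proposition \ref{p:approx} to $N$, with $\eta^2$ in place of $\eps$. We get a domain
$M_0\subset N$, diffeomorphic to $M$ and with strongly minimal geodesics, such that
\[
\Lambda(M_0)\leq\big(2^{n/2}c_2+2\big)\eta^2\qquad\text{and}\qquad\vol(M_0)\geq c_1\eta-\eta^2.
\]
For small $\eta$, the restriction of $g$ to $M_0$ has all the required properties.
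\end{proof}

\section{Minimal fillings with closed geodesics}\label{s:cyl}
In this section we prove Theorem \ref{t:cylinder}. We regard $M$ as a domain in the flat manifold
$E:=(\R/L\Z)\times\R\times\R^{n-2}$ with coordinates $(x,y,z)$, so that $0\leq y\leq1$ on $M$. The
difficulty is that $x$ is only circle valued, and McShane's formula cannot be applied to it globally.
We extend instead the diagonal coordinates $(x\pm y)/\sqrt2$. At large distances their slope along
$\de M$ is strictly less than $1$, and this makes the formula local.

\begin{proof}[Proof of Theorem \ref{t:cylinder}]
Let $M'$ be a compact Riemannian manifold with $\de M'=\de M$, whose distance $d'$ satisfies
$d'\geq d_M\geq d_E$ on the boundary. We allow $M'$ to be non-orientable or disconnected, with
$d'=+\infty$ between different components. Set
\[
\rho:=d'(\cdot,\de M),\qquad U:=\{\rho<3\},\qquad S(p):=\{q\in\de M:d'(p,q)\leq20\}.
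\]

\emph{Step 1: local extensions.} Let $p\in U$, and let $I\subset\R/L\Z$ be a closed arc of length $L/2$
containing $x(S(p))$. On $Q:=\de M\cap\{x\in I\}$ the coordinate $x$ has a real lift $\tilde x$ with
$|\tilde x(q)-\tilde x(q')|$ equal to the distance in $\R/L\Z$. Hence $\tilde x$ and
$v_\pm:=(\tilde x\pm y)/\sqrt2$ are $1$-Lipschitz on $Q$ for $d'$. Define
\begin{equation}\label{e:upm}
u_+(p):=\min_{q\in Q}\big(v_+(q)+d'(p,q)\big),\qquad u_-(p):=\max_{q\in Q}\big(v_-(q)-d'(p,q)\big).
\end{equation}
Let $q_0\in S(p)$ be a boundary point nearest to $p$. For every $q\in Q$,
\[
|v_\pm(q)-v_\pm(q_0)|\leq\frac{|\tilde x(q)-\tilde x(q_0)|+1}{\sqrt2}\leq\frac{d'(p,q)+\rho(p)+1}{\sqrt2}.
\]
If $q$ realizes either extremum in \eqref{e:upm}, comparison with $q_0$ gives
$d'(p,q)\leq\rho(p)+|v_\pm(q)-v_\pm(q_0)|$. Therefore
\[
d'(p,q)\leq(\sqrt2+1)^2\rho(p)+\sqrt2+1<20.
\]
So both extrema are attained on $S(p)$. The set $x(S(p))$ has diameter at most $40<L/2$, and thus any
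two choices of $I$ and $\tilde x$ give lifts which differ on $S(p)$ by a constant in $L\Z$. It follows
that
\[
X:=\frac{u_++u_-}{\sqrt2}\ \bmod L\qquad\text{and}\qquad Y:=\frac{u_+-u_-}{\sqrt2}
\]
do not depend on these choices.

Moreover, the arc of length $L/2$ centered at $x(q_0)$ contains $x(S(p'))$ for all $p'\in U$ with
$d'(p,p')<1$, because $20+1+3\leq L/4$. In particular a suitable arc always exists, and a single arc
can be used near $p$. With this choice, $u_\pm$ are $1$-Lipschitz near $p$. If $p\in\de M$, then
$u_\pm(p)=v_\pm(p)$.

\emph{Step 2: a map which does not increase volume.} Extend the coordinates $z_i$ from $\de M$ to
$1$-Lipschitz functions $Z_i$ on $U$ by \eqref{e:mcshane}. The map $F:=(X,Y,Z):U\to E$ is locally
Lipschitz and is the identity on $\de M$. In the local orthonormal coordinates
$\big((x+y)/\sqrt2,(x-y)/\sqrt2,z\big)$ of $E$, its components are $u_+$, $u_-$ and the $Z_i$. By
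Hadamard's inequality,
\begin{equation}\label{e:jac}
|\det DF|\leq1\quad\text{a.e.\ in }U.
\end{equation}
Let $q$ and $q'$ realize the two extrema in \eqref{e:upm}. Since $y\geq0$ on $\de M$, we have
\[
v_+(q)-v_-(q')\geq-\frac{d'(q,q')}{\sqrt2}\geq-\frac{d'(p,q)+d'(p,q')}{\sqrt2}.
\]
Hence $u_+(p)-u_-(p)\geq(1-1/\sqrt2)\big(d'(p,q)+d'(p,q')\big)$, which gives
\begin{equation}\label{e:proper}
Y\geq(\sqrt2-1)\,\rho\quad\text{on }U.
\end{equation}

\emph{Step 3: degree.} Let $E_*:=\{y<6/5\}\subset E$ and $U_*:=F^{-1}(E_*)$. The set $U_*$ is open in
$M'$ and contains $\de M$. Since $6/5<3(\sqrt2-1)$, inequality \eqref{e:proper} shows that $U_*$ lies in
a compact subset of $U$. Thus $F:U_*\to E_*$ is proper.

Glue $U_*$ and $M$ along their common boundary. We obtain an $n$-manifold without boundary, on which
$F$ and the inclusion of $M$ define a proper continuous map to the connected manifold $E_*$. This map
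omits $\{y<0\}$, so its degree modulo $2$ is zero. If a point of $\inte M$ were not in $F(U_*)$, it would
have exactly one preimage, near which the map is a homeomorphism, and the degree would be one.
Therefore $F(U)\supset M$. By \eqref{e:jac} and the area formula,
\[
\vol(M')\geq\int_U|\det DF|\geq\vol(M).\qedhere
\]
\end{proof}

\begin{remark}
Some lower bound on $L$ is necessary. For fixed $D$, the argument leading to \eqref{e:V} gives
$\Lambda(M)=O(L^2)$ as $L\downarrow0$, whereas $\vol(M)$ is proportional to $L$.
\end{remark}

\appendix

\section{General position}
We first prove the existence of walls.

\begin{lemma}\label{l:wall}
Let $N$ be a compact connected Riemannian manifold of dimension $n\geq2$ and let $\ell>0$. If $N$ is
closed, it has an $\ell$-wall. If $\de N\neq\emptyset$, there are embeddings of $N$ in $\inte N$,
arbitrarily $C^1$-close to the identity, whose images have an $\ell$-wall.
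\end{lemma}
\begin{proof}
Let $\ph_0$ be a smooth function on $N$ which is positive in the interior and equals the distance from
$\de N$ near $\de N$. Embed $N$ in some $\R^k$, and let $\mathcal P$ be the space of polynomials on
$\R^k$ of degree at most $2n$. For a unit vector $v$ tangent to $\inte N$, with geodesic $\gamma_v$, and
for $P\in\mathcal P$, set
\[
G(v,P):=\left(\frac{d^j}{dt^j}\Big|_{t=0}(\ph_0+P)(\gamma_v(t))\right)_{j=1,\ldots,2n}\in\R^{2n}.
\]
Given $v$, choose an affine function $b$ with $b(\gamma_v(0))=0$ and $db(v)\neq0$. Then
$b^j\circ\gamma_v$ vanishes at $0$ to order exactly $j$. So $G(v,\cdot)$ is an affine surjection, and $G$
is a submersion. The unit tangent bundle has dimension $2n-1$, hence $G^{-1}(0)$ is a manifold of
dimension $\dim\mathcal P-1$ and its projection to $\mathcal P$ has measure zero. For $P$ outside this
null set, $\ph:=\ph_0+P$ is nonconstant on every nontrivial geodesic segment in $\inte N$.

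Take $c>0$ small, then such a $P$ sufficiently small, and set $N_0:=\{\ph\geq c\}$. If $N$ is closed,
then $N_0=N$. Otherwise $N_0\subset\inte N$ is the image of an embedding of $N$ as $C^1$-close to the
identity as we wish.

Let $\gamma:[0,\ell]\to N_0$ be a geodesic. On some open interval $\ph\circ\gamma$ has nonzero
derivative. By Sard's theorem, $\gamma$ therefore crosses transversally, at an interior time, a regular
level $\{\ph=c'\}$ with $c'>c$. Every geodesic sufficiently close to $\gamma$ does the same. The
geodesics $[0,\ell]\to N_0$ form a compact set, so finitely many regular levels are enough for all of
them. These levels are disjoint closed two-sided hypersurfaces in $\inte N_0$, and their union is an
$\ell$-wall.
\end{proof}

The second lemma says that a coarse local bound on distances improves to uniform convergence, when
the removed set concentrates on a submanifold. For a subset $Y_r$ of $Y$, we denote by $d_{Y_r}$ the
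infimum of the lengths of paths in $Y_r$.

\begin{lemma}\label{l:detour}
Let $Y$ be a compact connected Riemannian manifold, with or without boundary. Let $Z\subset Y$ be a
compact submanifold of positive codimension with $\de Z=Z\cap\de Y$. Let $Y_r\subset Y$ be closed sets,
defined for small $r>0$. Assume that for some $a,C>0$:
\begin{itemize}
\item[(i)] $Y_r$ contains all points at distance at least $Cr$ from $Z$;
\item[(ii)] $d_{Y_r}(x,x')\leq C\big(d_Y(x,x')+r\big)$ whenever $x,x'\in Y_r$ and $d_Y(x,x')<a$.
\end{itemize}
Then, for every $\tau>0$, we have $d_{Y_r}\leq d_Y+\tau$ on $Y_r\times Y_r$ for all sufficiently
small $r$.
\end{lemma}
\begin{proof}
Fix $\sigma\in(0,a)$ and a finite set $P\subset\inte Y\setminus Z$ such that every point of $Y$ is at
distance less than $\sigma$ from $P$. Join each pair $p,p'\in P$ by a smooth path in $\inte Y$, transversal
to $Z$ and of length at most $d_Y(p,p')+\sigma$. There is $J\geq1$ such that each of these paths meets
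$Z$ at most $J$ times. Enclose the meeting times in disjoint subarcs of length less than $\sigma/J$,
with endpoints outside $Z$.

By (i), for small $r$ the set $P$ and the closures of the remaining parts of the paths lie in $Y_r$.
Applying (ii) to the endpoints of each subarc, we get
\[
d_{Y_r}(p,p')\leq d_Y(p,p')+\sigma+C(\sigma+Jr).
\]
Given $x,x'\in Y_r$, choose $p,p'\in P$ at distance less than $\sigma$ from them. Two more applications
of (ii) yield
\[
d_{Y_r}(x,x')\leq d_Y(x,x')+3(1+C)\sigma+C(J+2)r.
\]
It suffices to choose first $\sigma$ and then $r$ small.
\end{proof}

\end{document}
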